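\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbf s}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\slh}{\widehat{\mathfrak{sl}}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\n}{\mathfrak n}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathbf U}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Quantum toroidal superalgebras in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

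\begin{abstract}
To a compact oriented surface $\Sigma\neq S^2$ with $m+n\geq3$ signed marked points we attach a superalgebra whose generators are simple arcs and whose relations are supported in discs. We prove that it is a flat deformation of the enveloping algebra of centrally extended $\mathfrak{sl}_{m|n}$ over the (twisted) group algebra of $\pi_1(\Sigma)$, and that every mapping class induces an automorphism.

The disc gives $U_\hbar\gl_{m|n}$. For $m\neq n$ and $m+n\geq5$, the annulus and the torus give the quantum affine and the quantum toroidal superalgebras.
\end{abstract}
\maketitle

\section{Introduction}
In this paper, we show that the quantum toroidal algebra of $\gl_{m|n}$ is the genus one member of a family of quantum superalgebras attached to surfaces.

Bezerra and Mukhin \cite{BM1}, \cite{BM2} defined the quantum toroidal algebra $\E_\s$ of a parity sequence $\s$ in terms of currents. Extending the work of Miki \cite{M}, they constructed an action of the toroidal braid group and an automorphism which exchanges the vertical and horizontal subalgebras. These are the symmetries of a torus with $m+n$ marked points. The currents, however, single out one direction on the torus, and this makes the Miki automorphism hard to construct and to compute. Two questions arise. Is there a definition in which all these symmetries are visible? Can the torus be replaced by another surface?

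We answer both questions. Let $\Sigma$ be a compact connected oriented surface other than the sphere. Let $P\subset\Sigma$ consist of $m$ positive and $n$ negative points, $m+n\geq3$. Every disc in $\Sigma$ carries a quantum general linear superalgebra, in which every simple arc between marked points has a root vector. The algebra $\U(\Sigma,P)$ has one generator for each arc of $\Sigma$, and its relations are those which hold in some disc, see Definition \ref{defU}. A diffeomorphism acts by moving the arcs and multiplying the generators by Cartan elements, see Proposition \ref{mcg}.

The difficulty is to prove that such an algebra does not collapse. Our main result, Theorem \ref{main}, states that $\U(\Sigma,P)$ is a flat deformation over $\C[[\hbar]]$ of the enveloping algebra of
$$
\g=\{X\in\gl_{m|n}(R)\ |\ \str X\in\C+[R,R]\}\ \oplus\ H_1(\Sigma,\C).
$$
Here $H_1(\Sigma,\C)$ is central, and $R$ is the group algebra of $\pi_1(\Sigma)$, or a generic quantum torus if $\Sigma$ is the torus. Thus a closed surface of genus $g$ gives an algebra with a PBW basis and $2g$ independent central charges. For the torus we recover $\E_\s$, see Theorem \ref{torus}, and an automorphism exchanging the vertical and horizontal subalgebras comes from the rotation by a right angle.

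\medskip

We have no coproduct and no large supply of modules in higher genus, so flatness is proved directly. We cut $\Sigma$ along four parallel curves. If each piece has many marked points, then a graded version of $\g$ is Koszul in low degrees. Hence every syzygy among the relations involves at most three of the curves, and lives on a simpler surface. To obtain many marked points, we add them in pairs of opposite signs. Afterwards we remove them by taking the cohomology of an odd root vector, as in the construction of Duflo and Serganova \cite{DS}. The proof therefore uses superalgebras even when $n=0$.

\medskip

Let us discuss earlier work. For toroidal $\gl_1$, a presentation with visible modular symmetry is due to Burban and Schiffmann \cite{BS}, and a skein model at special parameters to Morton and Samuelson \cite{MS1}. For toroidal $\gl_n$, Negu\c t \cite{N} found a PBW basis organized by slopes. Shuffle realizations in the super case are studied in \cite{NT}, and Miki's construction was extended to other Dynkin types by Laurie \cite{La}. All of this concerns genus one. In higher genus there are Hecke algebras of surface braid groups \cite{E}, \cite{MS2}, but already for the torus Schur duality \cite{VV} gives only modules with trivial central charges. The idea that root vectors are arcs appears in skew Howe duality for the disc \cite{CKM} and the annulus \cite{Q}, and a commutative counterpart is Ng's cord algebra \cite{Ng}. To our knowledge, the algebras $\U(\Sigma,P)$ are new for all surfaces other than the disc, the annulus and the torus, even when $n=0$.

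The parameter $q=e^\hbar$ is formal throughout; we do not treat numerical values of $q$. The mapping class group acts modulo diagonal automorphisms, and we make no claim about faithfulness.

\medskip

The paper is organized as follows. Section \ref{disc sec} attaches root vectors to arcs in a disc. Section \ref{def sec} contains the definition of $\U(\Sigma,P)$, its symmetries and its classical limit. Flatness is proved in Section \ref{flat sec}. The annulus and the torus are treated in Section \ref{tor sec}.

\section{Quantum superalgebra $U_\hbar\gl_{m|n}$}\label{disc sec}
In this section, we recall the braid group action and restate it in terms of arcs.

\subsection{Conventions}
Brackets, tensor products, exterior and symmetric powers are taken in the super sense. Algebras over $\C[[\hbar]]$ are $\hbar$-adically complete, and \emph{flat} means topologically free. We often use the following fact: a homomorphism into a flat algebra is bijective if it is bijective modulo $\hbar$.

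Let $\s=(s_1,\dots,s_k)$, $s_i=\pm1$. The algebra $U_\hbar\gl_\s$ is generated by commuting even elements $\mu_1,\dots,\mu_k$ and by $e_i,f_i$, $1\leq i<k$, of parity $(1-s_is_{i+1})/2$. We have
$$
[\mu_j,e_i]=s_j(\delta_{j,i}-\delta_{j,i+1})e_i,\qquad [\mu_j,f_i]=-s_j(\delta_{j,i}-\delta_{j,i+1})f_i,
$$
and the Drinfeld--Jimbo relations of \cite[Section 2.2]{BM2} with $t_i=q^{\mu_i-\mu_{i+1}}$. This algebra is a flat deformation of $U(\gl_\s)$, see \cite{Y1}. Modulo $\hbar$, we have $e_i=\mathbf e_{i,i+1}$, $f_i=s_i\mathbf e_{i+1,i}$ and $\mu_i=s_i\mathbf e_{i,i}$, where $\mathbf e_{i,j}$ are the matrix units.

\subsection{Braid group action}
In the next proposition, signs and parities on a right hand side refer to the algebra which contains it.

\begin{prop}[{\cite[Section 8.2]{Y2}, \cite[Section 3.2]{BM2}}]\label{braid}
There are isomorphisms $T_i:U_\hbar\gl_\s\to U_\hbar\gl_{\sigma_i\s}$, $\sigma_i=(i,i+1)$, which permute the $\mu_j$, reduce to $\sigma_i$ modulo $\hbar$, and satisfy the braid relations. The images of $e_j,f_j$ are expressed through the Chevalley generators of the nodes $i,j$ only. We have
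\begin{align}
&T_i(y_j)=y_j\quad(|i-j|>1),\qquad T_iT_{i\pm1}(y_i)=y_{i\pm1}\qquad(y=e,f),\label{T1}\\
&T_i(e_i)=s_if_it_i,\qquad T_i^2(e_i)=t_i^{-1}e_it_i^{-1},\label{T2}\\
&T_i(e_{i+1})=e_ie_{i+1}-\epsilon q^{-s_{i+1}}e_{i+1}e_i,\qquad
T_i^{-1}(e_{i+1})=q^{-s_{i+1}}e_ie_{i+1}-\epsilon e_{i+1}e_i,\label{T3}
\end{align}
where $\epsilon=(-1)^{|e_i||e_{i+1}|}$. \qed
\end{prop}

We have changed some signs. To get the map $T_{i,\s}$ of \cite{BM2}, first conjugate by the diagonal matrix with entries $s_{i+1},-s_i$ in the places $i,i+1$ and $1$ elsewhere, and then apply our $T_i$. The braid relations and \eqref{T1} survive this change, since they hold up to conjugation by a diagonal sign matrix and they hold modulo $\hbar$.

\subsection{Root vectors of arcs}
An \emph{arc} in a surface with marked points is a smooth embedded path $\gamma$ from a marked point $p$ to a different marked point $p'$ which meets no other marked point. The reversed arc is $\bar\gamma$.

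Let $D$ be an oriented disc with a metric, a nowhere vanishing vector field $\xi$, and marked points $p$ with signs $s_p$. A \emph{framing} of an arc is a continuous real branch $\theta$ of the angle from $\xi$ to its tangent vector.

First, let $D\subset\C$ have marked points $1,\dots,k$ with signs $\s$, and let $\xi=\partial_x$. We identify $T_i$ with the clockwise half twist of the segment $[i,i+1]$. Every framed arc $(\gamma,\theta)$ is obtained from some $([i,i+1],0)$ by an isotopy of the plane which moves the marked points along a braid $b$. Set
$$
X^+_{\gamma,\theta}=T_b(e_i),\qquad X^-_{\gamma,\theta}=T_b(f_i)\qquad\text{in } U_\hbar\gl_\s.
$$

\begin{lem}\label{root}
The elements $X^\pm_{\gamma,\theta}$ depend only on the isotopy class of the framed arc. Every $(D,\xi)$ has a well defined algebra $U_\hbar\gl(D)$ with elements $\mu_p$ and $X^\pm_{\gamma,\theta}$, and inclusions of discs induce homomorphisms preserving these elements. Moreover,
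\begin{equation}\label{rot}
X^+_{\gamma,\theta+2\pi}=q^{\mu_p-\mu_{p'}}X^+_{\gamma,\theta}\,q^{\mu_p-\mu_{p'}},\qquad
X^-_{\gamma,\theta}=s_pX^+_{\bar\gamma,\theta-\pi}\,q^{\mu_{p'}-\mu_p}.
\end{equation}
\end{lem}
\begin{proof}
Two choices of $b$ differ by a braid in which the segment moves as an untwisted band, cf. \cite{FRZ}. Such a braid is a product of half twists away from the band and of crossings of the band with one strand. These act as in \eqref{T1}, which proves the first claim.

For a general disc, choose an identification with a standard one, together with a homotopy from $\xi$ to $\partial_x$. Two such choices differ by a braid, and $T_b$ identifies the two algebras. For $D\subset D'$, we can make the choice so that $D$ is a standard disc around the first few points of $D'$. Finally, \eqref{rot} is \eqref{T2}.
\end{proof}

In particular, root vectors of disjoint arcs supercommute. We also need one computation.

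\begin{lem}\label{pair}
Let $k=4$ and $s_2=-s_3$. Let $\gamma_+$ and $\gamma_-$ be the arcs from $1$ to $4$ in the upper and lower half planes, with $|\theta|\leq\pi/2$. Then
$X^+_{\gamma_+,\theta}-X^+_{\gamma_-,\theta}=\pm(q-q^{-1})[e_2,e_1e_3]$.
\end{lem}
\begin{proof}
The two root vectors are $T_1^{-1}T_2^{-1}(e_3)$ and $T_1T_2(e_3)$. Put $s=s_2$, $\epsilon=(-1)^{|e_1|}$ and $\epsilon'=(-1)^{(|e_1|+1)|e_3|}$. By \eqref{T3}, they equal
$$
e_1e_2e_3-\epsilon q^{\pm s}e_2e_1e_3-\epsilon'q^{\mp s}e_3e_1e_2+\epsilon\epsilon'e_3e_2e_1 .
$$
Since $\epsilon'e_3e_1=(-1)^{|e_3|}e_1e_3$, the difference is as stated.
\end{proof}

\section{Quantum superalgebra $\U(\Sigma,P)$}\label{def sec}
In this section, we define the algebra of a surface and give a few properties.

\subsection{Definition of $\U(\Sigma,P)$}
Let $\Sigma\neq S^2$ be a compact connected oriented surface. Let $P$ be a set of $N=m+n\geq3$ interior points, with $s_p=1$ for $m$ of them and $s_p=-1$ for the others. We fix a metric, a finite-dimensional vector space $\z$, a closed $\z$-valued $1$-form $\omega$, and a $2$-form $\beta=\beta_0+\hbar\beta_1$, with $\beta_0$ complex valued and $\beta_1$ $\z$-valued. If $\Sigma$ is closed of genus at least two, we assume $\beta_0=0$. If $\Sigma$ is the torus, we assume that $\kappa=\exp\int_\Sigma\beta_0$ is not a root of unity.

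The \emph{standard data} are $\z=H_1(\Sigma,\C)$, a form $\omega$ whose integral over a cycle is the class of that cycle, and $\beta=0$. The exception is the torus $\R^2/\Z^2$, where we take the flat metric, $\omega=c_1dx+c_2dy$ and $\beta=\rho\,dx\wedge dy$, $e^\rho=\kappa$. General data are needed because they restrict to subsurfaces.

Set
$$
\h=\z\oplus\bigoplus_{p\in P}\C\mu_p,\qquad h_\gamma=\mu_p-\mu_{p'}+\int_\gamma\omega\qquad(\gamma\text{ an arc from }p\text{ to }p').
$$

Let $D$ be a closed disc in the interior of $\Sigma$ with $\partial D\cap P=\emptyset$, and choose a field $\xi$ on $D$. Let $\U(D)$ be obtained from $U_\hbar\gl(D)$ by adjoining $\z$ and $\mu_r$, $r\in P\setminus D$, as central variables. We identify the Cartan generator of $U_\hbar\gl(D)$ at $p$ with $\mu_p-\nu(p)$, where $d\nu=\omega$ on $D$. The choice of $\nu$ does not matter, since a simultaneous shift of the Cartan generators commutes with all $T_i$. Then $\h\subset\U(D)$, and $\mu_p-\mu_{p'}$ in \eqref{rot} becomes $h_\gamma$.

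A surface need not have a nowhere vanishing vector field, so we remove the dependence on $\xi$. Let $\varphi$ be the connection form in the frame $\xi$, so that $d\theta+\varphi$ is the geodesic curvature form of any curve. Choose a $1$-form $\eta$ on $D$ with values in $\C\oplus\hbar\z$ such that $d\eta=\beta-\frac\hbar\pi\varphi\wedge\omega$. For an arc $\gamma$ in the interior of $D$, let $\theta_0,\theta_1$ be the values of a framing at $p,p'$, and set
\begin{equation}\label{norm}
E^D_\gamma=e^{\int_\gamma\eta}\,q^{-a}X^+_{\gamma,\theta}\,q^{-a},\qquad
a=\frac1{2\pi}\Bigl(\theta_0\mu_p-\theta_1\mu_{p'}+\int_\gamma\theta\,\omega\Bigr).
\end{equation}

\begin{lem}\label{gauge}
The element $E^D_\gamma$ does not depend on the framing. A change of $\xi$ and $\eta$ changes the family $(E^D_\gamma)$ by an automorphism of $\U(D)$ which fixes $\h$.
\end{lem}
\begin{proof}
Adding $2\pi$ to $\theta$ adds $h_\gamma$ to $a$, so the first claim follows from \eqref{rot}. Adding $dg$ to $\eta$ multiplies $E^D_\gamma$ by $e^{g(p')-g(p)}$, and this is an automorphism because $\U(D)$ is graded by weights.

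Now rotate $\xi$ by an angle function $f$. Then $\theta$ becomes $\theta-f$ and $\varphi$ becomes $\varphi+df$, so we may replace $\eta$ by $\eta-\frac\hbar\pi f\omega$. The integrals of $f\omega$ cancel, and $E^D_\gamma$ becomes $q^bE^D_\gamma q^b$, where $2\pi b=f(p)\mu_p-f(p')\mu_{p'}$. This is conjugation by $q^Q$ with $2\pi Q=\sum_{r\in P\cap D}s_rf(r)\mu_r^2$.
\end{proof}

The elements $E^D_\gamma$ and $\h$ generate $\U(D)$. By Lemmas \ref{root} and \ref{gauge}, an inclusion $D\subset D'$ gives a homomorphism $E^D_\gamma\mapsto E^{D'}_\gamma$.

\begin{dfn}\label{defU}
The superalgebra $\U(\Sigma,P)$ is generated by $\h$ and by elements $E_\gamma$ of parity $(1-s_ps_{p'})/2$, one for each arc $\gamma$ in the interior of $\Sigma$. Its defining relations are, for all discs $D$, the relations satisfied by $\h$ and the $E^D_\gamma$ in $\U(D)$.
\end{dfn}

If $\Sigma$ is a disc, then $\U(\Sigma,P)=\U(D)$ for any disc $D\supset P$. For a possibly disconnected subsurface $\Sigma'\subset\Sigma$, we define $\U(\Sigma')$ in the same way, using $\h$ and the arcs and discs in $\Sigma'$. We also require arcs in different components to supercommute. Two disjoint arcs in a connected surface lie in a common disc, so inclusions of subsurfaces induce homomorphisms.

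\subsection{Morphisms}
Let $f$ be an orientation preserving diffeomorphism which respects marked points and signs. We call an isomorphism \emph{monomial over $f$} if it induces $f_*$ on $\z=H_1(\Sigma,\C)$, sends $\mu_p$ to $\mu_{f(p)}$ modulo $\z$, and sends each $E_\gamma$ to a central unit times $q^bE_{f\gamma}q^b$, with $b\in\h$ depending on $\gamma$. An automorphism which is monomial over the identity is \emph{diagonal}.

\begin{prop}\label{mcg}
For the standard data, there is a monomial isomorphism $\U(\Sigma,P)\to\U(\Sigma,fP)$ over every $f$. Hence $\U(\Sigma,P)$ depends only on $\Sigma,m,n$ (and $\kappa$ for the torus), and the mapping class group of $(\Sigma,P,s)$ acts on it modulo diagonal automorphisms.
\end{prop}
\begin{proof}
The map $E_\gamma\mapsto E_{f\gamma}$ is an isomorphism onto the algebra defined by the transported data. So it suffices to compare different data. Each of the following changes multiplies $E^D_\gamma$ by factors which do not depend on $D$, and hence gives a monomial isomorphism over the identity.

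(a) Add $d\zeta$ to $\beta$ and $\zeta$ to $\eta$. The factor is $e^{\int_\gamma\zeta}$.

(b) Add $dg$ to $\omega$, $g(p)$ to $\mu_p$, $\frac\hbar\pi g\,d\varphi$ to $\beta$, and $\frac\hbar\pi g\varphi$ to $\eta$. Note that $d\varphi$ is a global form. Then $h_\gamma$ is unchanged, and integration by parts gives the factor $\exp\bigl(\frac\hbar\pi\int_\gamma g\,(d\theta+\varphi)\bigr)$.

(c) Change the metric, and identify orthonormal frames by the positive square root. Then $\varphi$ changes by a global $1$-form $\alpha$, and $\theta$ by a global function of the tangent direction. Add $\frac\hbar\pi\alpha\wedge\omega$ to $\beta$. Then $\eta$ is unchanged, and the change of $a$ does not depend on $D$.

Using (b) and (c), we restore the original metric and $\omega$. This changes $\beta$ only by a form with values in $\hbar\z$. If $\Sigma$ has boundary, (a) restores $\beta$. If $\Sigma$ is closed and $\chi(\Sigma)\neq0$, we first correct $\int\beta$ by (b) with constant $g$.

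For the torus, write $f$ as a product of a linear map and a diffeomorphism isotopic to the identity. Both metrics are flat, so $d\varphi=0$. For a linear map, $\alpha=0$. For the other factor, $\alpha$ is closed with periods in $2\pi\Z$, and hence exact by continuity. Thus $\int\beta$ does not change, and (a) applies.

Finally, by \eqref{norm}, the generators of isotopic arcs differ by Cartan factors. So a diffeomorphism isotopic to the identity relative to $P$ gives a diagonal automorphism.
\end{proof}

\subsection{The classical limit}
Let $\A$ be spanned by symbols $[\gamma]$, where $\gamma$ is any path with ends in $P$. If a homotopy with fixed ends sweeps out a chain $S$ with $\partial S=\gamma'-\gamma$, we set $[\gamma']=e^{\int_S\beta_0}[\gamma]$. The product is concatenation, and the parity is defined as for $E_\gamma$. Then $\A\cong\operatorname{Mat}_{m|n}(R)$. Here $R$ is the group algebra of $\pi_1=\pi_1(\Sigma)$, or the quantum torus with parameter $\kappa$ if $\Sigma$ is the torus.

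We make $\A\oplus\z$ a Lie superalgebra with $\z$ central, using the cocycle
$$
([\gamma],[\gamma'])\mapsto s_p\Bigl(\int_\gamma\omega\Bigr)\cdot(\text{coefficient of the constant path }1_p\text{ in }[\gamma][\gamma']),
$$
where $\gamma$ starts at $p$. Put $\mu_p=s_p1_p$, so that the bracket of $[\gamma]$ and $[\bar\gamma]$ is $s_ph_\gamma$. Let
$$
\g=\g(\Sigma)=\h+[\A,\A].
$$
For the standard data, this is the Lie superalgebra of the introduction. The same definition applies to subsurfaces.

For a unital algebra $R$, the Steinberg Lie superalgebra $\mathfrak{st}_{m|n}(R)$ is generated by $S_{ij}(u)$, $i\neq j$, linear in $u\in R$, with relations
\begin{equation}\label{St}
[S_{ij}(u),S_{jk}(v)]=S_{ik}(uv)\quad(i\neq k),\qquad [S_{ij}(u),S_{kl}(v)]=0\quad(j\neq k,\ i\neq l).
\end{equation}
For $N\geq3$, the kernel of $\mathfrak{st}_{m|n}(R)\to\gl_{m|n}(R)$ is the cyclic homology $HC_1(R)$, see \cite{KL}, \cite{CS}. For our algebras $HC_1(R)=H_1(\Sigma,\C)$. For the quantum torus, see \cite{BGK}. In the other cases this follows from \cite{Bu}, since nontrivial elements of $\pi_1$ have infinite cyclic centralizers. Thus the kernel is spanned by the elements
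\begin{equation}\label{HC}
[S_{12}(w),S_{21}(w^{-1})]-[S_{12}(1),S_{21}(1)]\qquad(w\in\pi_1).
\end{equation}

\begin{prop}\label{classical}
The map $E_\gamma\mapsto[\gamma]$ is an isomorphism $\U(\Sigma,P)/\hbar\to U(\g)$.
\end{prop}
\begin{proof}
We have $\U(\Sigma,P)/\hbar=U(L)$, where $L$ is generated by $\h$ and elements $e_\gamma$ with the relations of all $\g(D)$. There is a homomorphism $L\to\g$.

We first show that homotopic arcs from $p$ to $p'$ give proportional elements of $L$. Suppose that they become isotopic when the other marked points are erased. Then they are joined by a sequence of arcs in which any two neighbours lie in a common disc, and the claim follows.

Next, let $f$ be the square of the half twist along some arc from $p$ to $p'$. It becomes isotopic to the identity when $p$ or $p'$ is erased. Hence $e_{f\alpha}$ is proportional to $e_\alpha$ whenever $\alpha$ has exactly one end in $\{p,p'\}$. An arc $\gamma$ from $p$ to $p'$ lies in a disc with a third marked point $r$. In this disc, $e_\gamma$ is proportional to $[e_\alpha,e_{\alpha'}]$, where $\alpha$ goes from $p$ to $r$ and $\alpha'$ from $r$ to $p'$. Applying $f$ to the disc, we see that $e_{f\gamma}$ is proportional to $e_\gamma$.

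The pure braid group of the points $p,p'$ in $\Sigma$ acts transitively on isotopy classes of arcs from $p$ to $p'$. The stabilizer of $\gamma$ maps onto the diagonal of $\pi_1\times\pi_1$. By general position, the kernel of the map to $\pi_1\times\pi_1$ is generated by the elements $f$. Hence homotopic arcs differ by a product of such elements, and the claim is proved.

By dragging the marked points along loops, we can represent any class of paths with distinct ends by an arc. So we obtain well defined elements $S_{ij}(u)\in L$ which lift the off-diagonal part of $\A$. In the same way, two prescribed classes can be realized in one disc if they have at most one end in common. This gives \eqref{St}, except for $(i,j)=(k,l)$. That case follows by writing $S_{ij}(v)=[S_{ir}(v),S_{rj}(1)]$.

Thus $L$ is the sum of $\h$ and a quotient of $\mathfrak{st}_{m|n}(R)$, and it maps onto $\g$. The brackets in \eqref{HC} lie in $\h$ by the disc relations, and so do all $[S_{ij}(1),S_{ji}(1)]$. Therefore the kernel of $L\to\g$ is contained in $\h$, and it is zero.
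\end{proof}

\section{Flatness}\label{flat sec}
In this section, we prove the main result.

\begin{thm}\label{main}
Let $\Sigma\neq S^2$ and $m+n\geq3$. Then $\U(\Sigma,P)$ is a flat deformation of $U(\g)$.
\end{thm}

\subsection{Cutting the surface}
A \emph{cut system} is a family of disjoint simple curves $c_e$ which avoid $P$, of one of two kinds.
\begin{itemize}
\item[(A)] The surface $\Sigma$ is not a disc, and the $c_e$ are four parallel copies of a non-separating curve $c$. This curve is closed if $\Sigma$ is closed, and has its ends on $\partial\Sigma$ otherwise.
\item[(B)] The surface $\Sigma$ is a disc, and the $c_e$ are finitely many curves with ends on $\partial\Sigma$.
\end{itemize}
The dual graph $\Gamma$ is a cycle of length four or a tree. For a set $J$ of its edges, let $\Sigma_J$ be obtained by cutting $\Sigma$ along all $c_e$ with $e\notin J$. Put $\g_J=\g(\Sigma_J)\subset\g$. The components $\Sigma_v$ of $\Sigma_\emptyset$ correspond to the vertices of $\Gamma$. We call the cut system \emph{ample} if every $\Sigma_v$ contains at least seven marked points of each sign. We assume this in Sections 4.1--4.3.

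Let $\mathcal T$ be the tree dual to the lifts of the curves in the universal cover. The \emph{length} of a path is the distance in $\mathcal T$ between the ends of a lift. Length defines an increasing filtration $F_\ell$ on $\A$, and hence on $\g$ and on $\A/[\A,\A]$. We put $\z\subset F_0\g$.

\begin{lem}\label{basis}
The space $F_1\g$ has a basis $\mathcal X$, in which each element $y$ has a support $J(y)$ of at most one edge, such that $\mathcal X_J=\{y\ |\ J(y)\subset J\}$ is a basis of $F_1\g_J$ for every $J$.
\end{lem}
\begin{proof}
We take a basis of $\g_\emptyset$ with empty supports, and the classes of paths of length one, each supported on the edge that it crosses.

It remains to describe $F_0\g_J/\g_\emptyset$. This is the space of linear relations which the nontrivial free homotopy classes of loops in the $\Sigma_v$ acquire in $\Sigma_J$. It is zero if the $c_e$ are not closed. If they are closed, it is spanned by the relations $\delta_{e,r}$, $e\in J$, $r\neq0$, which compare the copies of $c_e^r$ on the two sides of $c_e$.

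The $\delta_{e,r}$ are linearly independent. Indeed, a dependence could only come from a trip around $\Gamma$. In genus at least two, the two boundary curves of $\Sigma$ cut along $c$ are not freely homotopic in the cut surface. In genus one, the trip multiplies the class by $\kappa^{\pm r}\neq1$. We add to $\mathcal X$ a lift of $\delta_{e,r}$ to $F_0\g_{\{e\}}$, with support $\{e\}$.
\end{proof}

\subsection{A Koszul property}
Let $\n=\bigoplus_{\ell>0}F_\ell\g/F_{\ell-1}\g$.

\begin{lem}\label{koszul}
For $k\leq3$, the Lie homology $H_k(\n)$ is concentrated in length $k$. The same holds for every $\Sigma_J$ in place of $\Sigma$.
\end{lem}
\begin{proof}
We treat $\Sigma$; the proof for $\Sigma_J$ is identical. Call a complex \emph{pure} if, for every $k$, its homology in degree $k$ has length $k$.

Let $\mathfrak l$ and $\mathfrak a$ be the parts of positive length in $\gr\A$ and $\gr(\A/[\A,\A])$. We have an exact sequence $0\to\n\to\mathfrak l\to\mathfrak a\to0$ of Lie superalgebras, with $\mathfrak a$ abelian. Hence $H_*(\n)$ is the homology of
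$$
C=\Lambda\mathfrak l\otimes\Sym\mathfrak a .
$$
The degree is the number of factors from $\mathfrak l$. The differential is the sum of the Chevalley--Eilenberg differential and the map induced by $\mathfrak l\to\mathfrak a$.

\smallskip
\emph{Reduction to paths and cycles.} We follow the proof of the Loday--Quillen--Tsygan theorem, see \cite[Chapters 9, 10]{Lo}. A \emph{colour} is a pair $u=(v,\pm)$. Let $V_u$ be the ordinary vector space spanned by the points of that sign in $\Sigma_v$, and choose one of them as a base point. Then
$$
\mathfrak l=\bigoplus_{u,u'}V_u\otimes V_{u'}^*\otimes B_{u,u'},
$$
where $B$ is the non-unital graded superalgebra spanned by paths of positive length between base points. The reductive group $G=\prod_uGL(V_u)$ acts on $C$.

An irreducible constituent of $H_k(C)$, $k\leq3$, is detected by the coinvariants $H_k(C\otimes M)_G$, where $M$ is a tensor product of at most three spaces $V_u$ and at most three duals. In degrees up to four, the complex $C\otimes M$ involves at most seven spaces $V_u$, and $\dim V_u\geq7$. By the fundamental theorems of invariant theory, the coinvariants are then freely spanned by matchings of the spaces $V_u$ with their duals.

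A matching arranges the factors from $B$ into strings, whose ends are factors of $M$, and into cycles. The differential multiplies neighbouring factors, or sends a cycle with one factor to $\mathfrak a$. Thus, in degrees up to four, $(C\otimes M)_G$ is a direct sum of tensor products of bar complexes of $B$ and of $\Sym Z$. Here $Z$ is Connes' cyclic complex of $B$, shifted by one and augmented by $\mathfrak a$ in degree zero. Tensor products of copies of $B$ are taken over the idempotents of the colours. It suffices to show that the bar complex and $Z$ are pure.

\smallskip
\emph{The bar complex.} Let $\Omega$ be the set of lifts of the base points to the universal cover, and let $\Omega_t$ be the subset over a vertex $t$ of $\mathcal T$. A basis chain is a sequence $(y_0,\dots,y_k)$ in $\Omega$, modulo the free action of $\pi_1$, in which neighbours lie over distinct vertices. Joining these vertices by geodesics, we get an edge path $(t_0,\dots,t_\ell)$ in $\mathcal T$. The differential removes an inner point $y_i$ if the edge path does not backtrack there, and gives zero otherwise. It preserves $y_0$, $y_k$ and the edge path.

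The summand with fixed $y_0,y_k$ and edge path is therefore a tensor product $\bigotimes_{0<j<\ell}K_j$, shifted by one. Here
$$
K_j=\begin{cases}\C\Omega_{t_j}\ \text{ in degree }1&\text{if the path backtracks at }t_j,\\
(\C\Omega_{t_j}\twoheadrightarrow\C)\ \text{ in degrees }1,0&\text{otherwise}.\end{cases}
$$
Each $K_j$ has homology only in degree one. So the bar complex is pure.

\smallskip
\emph{The cyclic complex.} A chain of degree $k$ is now an element $w\in\pi_1$ with a sequence $(y_i)_{i\in\Z}$ such that $y_{i+k}=wy_i$, modulo $\pi_1$ and shifts of the index. It determines a periodic edge path $\tau=(w,(t_j))$ with $t_{j+\ell}=wt_j$, and the differential preserves $\tau$. Let $H$ be the stabilizer of $\tau$ in $\pi_1\times\Z$, modulo the period. Put $K=\bigotimes_{j\bmod\ell}K_j$. The summand of Connes' complex which belongs to $\tau$ is the complex of $H$-coinvariants of $K_{\geq1}$.

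The complex $K$ lives in degrees at most $\ell$ and is exact below degree $\ell$. Since $\pi_1$ acts freely on $\Omega$, the group $H$ permutes the basis lines of $K_{\geq1}$ with finite stabilizers. Hence $K_{\geq1}$ consists of projective $H$-modules.

If $\tau$ backtracks, then $K=K_{\geq1}$. It splits below degree $\ell$, so its coinvariants have homology only in degree $\ell$.

If $\tau$ does not backtrack, it is the axis of $w$, and $H$ is the centralizer of $w$ modulo $\langle w\rangle$. The degree zero term of $K$ is the line $\C w\subset R$, on which $H$ acts by conjugation. Thus the homology of the coinvariants in degree $k<\ell$ is $H_{k-1}(H,\C w)$. This vanishes for $k>1$: either $H$ is finite, or $\Sigma$ is the torus and the abelian group $H$ acts by a nontrivial character, because $\kappa$ is not a root of unity. The remaining groups $H_0(H,\C w)$ are exactly the summands of $\mathfrak a$, and they cancel against the augmentation. So $Z$ is pure.
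\end{proof}

\subsection{Gluing}
Let $W(\Sigma)$ be the colimit of the algebras $\U(\Sigma_J)$, $|J|\leq3$, along the maps induced by inclusions.

\begin{prop}\label{glue}
Suppose that $\U(\Sigma_J)$ is flat for all $|J|\leq3$. Then $W(\Sigma)$ is a flat deformation of $U(\g)$.
\end{prop}
\begin{proof}
We lift syzygies, as in the PBW theorem of \cite{BG}. Filter $\g$ by $0\subset F_1\g\subset F_2\g\subset\cdots$. The associated graded Lie superalgebra is $\mathfrak m=F_0\g\oplus\n$, where $F_0\g$ is an abelian direct summand in degree one. By Lemma \ref{koszul}, $H_k(\mathfrak m)=\operatorname{Tor}_k^{U(\mathfrak m)}(\C,\C)$ lies in degree $k$ for $k\leq3$.

Hence $U(\mathfrak m)$ is a quadratic algebra on the generators $\mathcal X$. Moreover, its syzygies are generated by cubic ones and by the trivial syzygies $r\cdot u\cdot r'-r\cdot u\cdot r'$, in which a product of two relations is read in two ways. The quadratic relations and the cubic syzygies are homogeneous with respect to the multiset of the supports of the generators.

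Choose a homogeneous basis of the quadratic relations. Each of its elements is a combination of brackets of generators, whose value in $\g$ lies in $F_1\g$. Subtracting this value, we get a relation $r$ of $U(\g)$ with a support $J(r)$ of at most two edges. Let $\mathcal R$ be the set of these relations, and let $\mathcal R_J$ consist of those with $J(r)\subset J$. Since $\gr U(\g)=U(\mathfrak m)$, the pair $(\mathcal X,\mathcal R)$ presents $U(\g)$. In the same way, $(\mathcal X_J,\mathcal R_J)$ presents $U(\g_J)$.

A homogeneous cubic syzygy has a support $J$ with $|J|\leq3$. Substituting $\mathcal R_J$ into it, we get an element of degree at most two which vanishes in $U(\g_J)$. This element is a linear combination of $\mathcal R_J$. So the cubic syzygy is the leading term of a syzygy of $\mathcal R_J$. By induction on the degree, all syzygies of $\mathcal R$ are generated by the trivial ones and by the syzygies of the $\mathcal R_J$, $|J|\leq3$.

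We now deform. By Proposition \ref{classical}, $\U(\Sigma_J)/\hbar=U(\g_J)$. Lift each $y\in\mathcal X$ to $\U(\Sigma_{J(y)})$. Then lift each $r\in\mathcal R$ to an element $\hat r\in\C\langle\mathcal X_{J(r)}\rangle[[\hbar]]$ which vanishes in $\U(\Sigma_{J(r)})$. For $|J|\leq3$, the map
$$
\C\langle\mathcal X_J\rangle[[\hbar]]\big/(\hat{\mathcal R}_J)\to\U(\Sigma_J)
$$
is bijective modulo $\hbar$ and has a flat target, so it is an isomorphism. It follows that $W(\Sigma)=\C\langle\mathcal X\rangle[[\hbar]]/(\hat{\mathcal R})$. It also follows, by flatness, that every syzygy of $\mathcal R_J$ lifts to a syzygy of $\hat{\mathcal R}_J$. Trivial syzygies lift as well. Thus every syzygy of $\mathcal R$ lifts.

Suppose that $\hbar u$ is a combination of the relations $\hat r$. Modulo $\hbar$, the coefficients of this combination form a syzygy of $\mathcal R$. After subtracting a lift of that syzygy, the coefficients are divisible by $\hbar$. So $u$ is a combination of the $\hat r$, and $W(\Sigma)$ is flat.
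\end{proof}

\begin{cor}\label{glue disc}
For a disc $D$ with an ample cut system, $W(D)\to\U(D)$ is an isomorphism.
\end{cor}
\begin{proof}
Each $D_J$ is a union of discs, so $\U(D_J)$ is flat. By Proposition \ref{glue}, the map is bijective modulo $\hbar$, and its target is flat.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The theorem holds for the disc. We treat surfaces with boundary by induction on the first Betti number, and closed surfaces afterwards.

Let $k\geq1$, and let $u$ be a polynomial in the generators such that $\hbar^ku\in\hbar^{k+1}\U(\Sigma,P)$. By Proposition \ref{classical}, it suffices to show that $u$ vanishes in $U(\g)$. The assumption follows from finitely many defining relations, taken modulo $\hbar^{k+1}$. Together with $u$, they involve a finite set of arcs and a finite set $\mathcal D$ of discs. For each of these arcs, we add to $\mathcal D$ a thin disc around it, which lies in all discs of $\mathcal D$ whose interiors contain the arc.

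\smallskip
\emph{Adding pairs.} Choose a cut system of kind (A) transverse to all $\partial D$, $D\in\mathcal D$. Add to $P$ pairs of points $a_j,b_j$, with $s_{a_j}=1$ and $s_{b_j}=-1$, joined by short disjoint arcs $\alpha_j$. The $\alpha_j$ must avoid $P$, the curves $c_e$, the boundaries $\partial D$, and the given arcs. We add enough pairs to make the cut system ample, and also the induced cut system of every $D\in\mathcal D$. Call the new set $P'$, and the new Lie superalgebra $\g'$.

For $|J|\leq3$, each component of $\Sigma_J$ is a disc or an annulus between two of the curves, or a copy of $\Sigma$ cut along $c$. An annulus between two curves occurs only when $\Sigma$ is closed. So the theorem is already known for each component. The algebra $\U(\Sigma_J)$ is the tensor product over $\Sym\z$ of the algebras of the components, which are free over $\Sym\z$ modulo $\hbar$. Hence it is flat. By Proposition \ref{glue}, the algebra $W=W(\Sigma)$ formed with the points $P'$ is a flat deformation of $U(\g')$.

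Let $D\in\mathcal D$. Each $D_J$ with $|J|\leq3$ lies in some $\Sigma_{J'}$ with $|J'|\leq3$. So Corollary \ref{glue disc} gives a homomorphism
\begin{equation}\label{DW}
\U(D,P')\to W.
\end{equation}
The source is generated by $\h$ and the arcs which cross the curves at most once. On these generators, the maps \eqref{DW} are compatible with inclusions of discs. Thanks to the thin discs, each of the given arcs thus has a well defined image $E_\gamma\in W$.

\smallskip
\emph{The differential.} Put $x=\sum_jE_{\alpha_j}\in W$. The summands are odd root vectors of disjoint arcs, so $x^2=0$. Grade $W$ by the eigenvalues of $\ad\sum_j\mu_{a_j}$. Then $\ad x$ is a differential of degree one and a derivation.

We compute its cohomology modulo $\hbar$. The superspace spanned by $P'$ is the sum of the span of $P$ and a complex which is acyclic for $x$. Hence the matrices with at least one index in $P'\setminus P$ form an acyclic complex. This complex is $\g'/\g$, because the supertrace of such a matrix can be compensated by an entry with indices in $P$. Thus $\g\subset\g'$ is a quasi-isomorphism, where $\g$ has zero differential. By the PBW theorem,
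\begin{equation}\label{coh}
H^0(W/\hbar)=U(\g),\qquad H^i(W/\hbar)=0\quad(i\neq0).
\end{equation}

\smallskip
\emph{Removing pairs.} Let $D\in\mathcal D$. Consider the arcs $\gamma\subset D$ which have ends in $P$ and avoid all $\alpha_j$. The images of their generators under \eqref{DW} are cocycles. We claim that, together with the Cartan space of $P$, their classes in $H^0(W)$ satisfy the relations of $\U(D,P)$.

Choose a disc $D^\flat\subset D$ which contains $P\cap D$ and avoids the $\alpha_j$. Then $\U(D,P)=\U(D^\flat)$ maps to the cocycles of $W$. This proves the claim for arcs in $D^\flat$. Any other arc can be moved into $D^\flat$ by isotopies and by passes across one $\alpha_j$ at a time. Under an isotopy, $E_\gamma$ changes by the same Cartan factors in $\U(D,P)$ and in $\U(D,P')$.

A pass takes place in a disc with four marked points $p,a_j,b_j,p'$, as in Lemma \ref{pair}. By Lemma \ref{gauge}, we may compute in that disc with a field $\xi$ tangent to the chain $p,a_j,b_j,p'$. Then $E_{\alpha_j}$ is a central unit times $e_2$. The element $e_1e_3$ supercommutes with all other $E_{\alpha_i}$. For $\alpha_i\not\subset D$, this holds in $W$ because it holds for the arcs in $D$ which cross the curves at most once. By Lemma \ref{pair}, the root vectors before and after the pass differ by a multiple of $[x,e_1e_3]$. In $\U(D,P)$ they are equal. The normalizing factors in \eqref{norm} are cocycles, and they are the same in both algebras. This proves the claim.

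\smallskip
Consequently, $u$ defines a cocycle $\bar u\in W$ such that $\hbar^k\bar u$ is exact in $W/\hbar^{k+1}$. Since $W$ is flat, we have an exact sequence
$$
H^{-1}(W/\hbar^k)\to H^0(W/\hbar)\xrightarrow{\ \hbar^k\ }H^0(W/\hbar^{k+1}).
$$
The first term vanishes by \eqref{coh} and induction on $k$. So the class of $\bar u$ in $H^0(W/\hbar)=U(\g)$ is zero. This class is the image of $u$, and the theorem is proved. \qed

\begin{cor}
Lift an ordered homogeneous basis of $\g$ to $\U(\Sigma,P)$. Then the ordered monomials, with odd elements occurring at most once, form a topological basis.

If $\Sigma'\subset\Sigma$ is a connected subsurface with at least three marked points and $\pi_1(\Sigma')\to\pi_1(\Sigma)$ is injective, then $\U(\Sigma')\to\U(\Sigma,P)$ is injective.
\end{cor}
\begin{proof}
Both statements hold modulo $\hbar$, and the algebras are flat.
\end{proof}

\section{The annulus and the torus}\label{tor sec}
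In this section, we assume that $m\neq n$ and $N\geq5$. The element $\lambda=\sum_ps_p\mu_p$ is central, and $\h$ is the direct sum of $\C\lambda$ and the span of the $h_\gamma$. For an algebra $A$, we write $A[\lambda]$ for the completed polynomial algebra over $A$.

\subsection{Quantum affine superalgebra}
We use three results of Yamane \cite{Y2}, where the algebra $U_\hbar\slh_\s$ is considered over $\C[[\hbar]]$. They are recalled in \cite[Sections 2, 3]{BM2}. First, modulo $\hbar$ the Drinfeld--Jimbo relations present $\slh_{m|n}$. Second, the maps $T_i$, $i\in\Z/N\Z$, and the rotation $\tau$ of the Dynkin diagram define an action of the extended affine braid group. Third, the elements
\begin{equation}\label{Dr}
x^+_{i,r}=(-1)^{ir}\mathcal X_i^{-r}(e_i),\qquad x^-_{i,r}=(-1)^{ir}\mathcal X_i^{r}(f_i)\qquad(1\leq i<N,\ r\in\Z)
\end{equation}
give the new Drinfeld presentation. Here $\mathcal X_i=\mathcal Y_1\cdots\mathcal Y_i$, $\mathcal Y_1=\tau T_{N-1}\cdots T_1$ and $\mathcal Y_{i+1}=T_i^{-1}\mathcal Y_iT_i^{-1}$, with the signs of \cite{BM2} in the maps $T_i$.

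Let $\mathbb A$ be the product of an interval and $\R/\Z$, with coordinates $(x,y)$ and the flat metric. Take $\omega=c_1dx+c_2dy$ and $\beta=\rho\,dx\wedge dy$. Place $p_1,\dots,p_N$ from left to right on $y=0$, with signs $\s$. The choices $\xi=\partial_x$ and $\eta=\rho x\,dy$ work in all discs at once. So, by \eqref{norm} and \eqref{rot}, we have well defined elements $X^\pm_{\gamma,\theta}\in\U(\mathbb A)$.

Let $\gamma_{i,r}$ be the straight segment from $p_i$ to $p_{i+1}+(0,r)$, with $|\theta|<\pi/2$. We omit its framing from the notation.

\begin{prop}\label{annulus}
There is a homomorphism $U_\hbar\slh_\s\to\U(\mathbb A)$ under which the elements $X^\pm_{\gamma_{i,\pm r}}$ are the images of a system of Drinfeld generators $x^\pm_{i,r}$, with central element $q^{c_2}$. For the standard data, $\U(\mathbb A,P)\cong U_\hbar\slh_\s[\lambda]$.
\end{prop}
\begin{proof}
Close the chain $\gamma_{1,0},\dots,\gamma_{N-1,0}$ by the segment from $p_N$ to $p_1+(0,1)$, framed with $0<\theta<\pi$. Send $e_i,f_i$ to the root vectors $X^\pm$ of these $N$ arcs, and $t_i$ to the corresponding $q^{h_\gamma}$. Each defining relation involves at most three nodes, and holds in a disc. So we obtain a homomorphism. For the standard data, the induced map $U_\hbar\slh_\s[\lambda]\to\U(\mathbb A,P)$ is bijective modulo $\hbar$ by Proposition \ref{classical}, and hence bijective by Theorem \ref{main}.

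The same construction applies to the image of the framed chain under any braid in $\mathbb A$. The formulas for $T_i$ hold in discs. Hence a half twist along the $i$-th arc composes the homomorphism with our $T_i$, and a cyclic shift of the chain composes it with $\tau$. The braid $\mathcal Y_i$ moves $p_i$ once around $\mathbb A$, straight up. So $\mathcal X_i^{-r}$ takes $\gamma_{i,0}$ to $\gamma_{i,r}$.

Restoring the signs of \cite{BM2}, we see that the elements \eqref{Dr} map to $\epsilon_i^rX^\pm_{\gamma_{i,\pm r}}$ for some $\epsilon_i=\pm1$. Modulo $\hbar$, the relation $(z-w)[x^+_i(z),x^+_{i+1}(w)]=0$ forces $\epsilon_i=\epsilon_{i+1}$. A common sign is removed by the substitution $z\mapsto-z$.
\end{proof}

\subsection{Quantum toroidal superalgebra}
Let $d\in\C^\times$ not be a root of unity. Let $\E_\s$ be the algebra of \cite[Definition 4.1]{BM2} over $\C[[\hbar]]$, with $K_i=q^{H_{i,0}}$ and $C=q^c$. Its generators are $c$ and $E_{i,r},F_{i,r},H_{i,r}$, where $i\in\Z/N\Z$ and $r\in\Z$.

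We recall its relations in the following form. Extend $\s$ periodically, and define $\nu_i$, $i\in\Z$, by $\nu_0=0$ and $\nu_i=\nu_{i-1}-s_i$. For each $k$, the elements
\begin{equation}\label{window}
d^{-r\nu_i}E_{i,r},\quad d^{-r\nu_i}F_{i,r},\quad d^{-r\nu_i}H_{i,r}\qquad(k<i<k+N)
\end{equation}
satisfy the new Drinfeld relations for the parity sequence $(s_{k+1},\dots,s_{k+N})$. Every defining relation of $\E_\s$ involves at most three nodes, and occurs among these.

\begin{thm}\label{torus}
Let $\Sigma$ be the torus with the standard data and $\kappa=d^{\,n-m}$. Then
$$\E_\s[\lambda]\cong\U(\Sigma,P).$$
In particular, $\E_\s$ is flat.
\end{thm}
\begin{proof}
Put $p_i=(i/N,0)$. For each $k$, let $\mathbb A_k$ be a vertical annulus which contains $p_{k+1},\dots,p_{k+N}$, with its real coordinate $x$. Using $\mathbb A_k$, we define
\begin{equation}\label{map}
E_{i,r}\mapsto d^{r\nu_i}X^+_{\gamma_{i,r}},\qquad F_{i,r}\mapsto d^{r\nu_i}X^-_{\gamma_{i,-r}},\qquad H_{i,0}\mapsto h_{\gamma_{i,0}},\qquad c\mapsto c_2 .
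\end{equation}
The images of the other $H_{i,r}$ are determined by the brackets $[E_{i,r},F_{i,r'}]$.

By \eqref{norm}, the root vectors in \eqref{map} depend on the annulus only through the factor $e^{-\int\eta}=e^{-\rho r(2i+1)/2N}$. Replacing $i$ by $i+N$ multiplies this factor by $\kappa^{-r}$, and multiplies $d^{r\nu_i}$ by $d^{r(n-m)}$. So \eqref{map} depends only on $i$ modulo $N$. By Proposition \ref{annulus} and \eqref{window}, it defines a homomorphism. By Theorem \ref{main}, it remains to check that this homomorphism is bijective modulo $\hbar$, after adjoining $\lambda$.

We have $\E_\s/\hbar=U(\mathfrak e)$ for a Lie superalgebra $\mathfrak e$. The nodes $1,\dots,N-1$ generate a quotient of $\slh_{m|n}$ in $\mathfrak e$, and so do the zero modes of all nodes. We denote their off-diagonal elements by $S_{ij}(Y^r)$ and $S_{ij}(X^r)$, respectively. The two families agree for $r=0$. They generate $\mathfrak e$, since $E_{0,r}$ and $F_{0,r}$ arise from $E_{0,0}$ and $F_{0,0}$ by brackets with $H_{1,\pm1}$.

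The generators of the nodes $0$ and $2$ supercommute. This gives
$$
[S_{N1}(X),S_{23}(Y^{\pm1})]=[S_{1N}(X^{-1}),S_{23}(Y^{\pm1})]=0.
$$
Since $N\geq5$, applying the operators $\ad S_{ab}(1)$ we can replace any index by an unused one. This gives the same relations for all quadruples of distinct indices. Further applications give the cases $i=k$ and $j=l$. So the second relation in \eqref{St} holds for all $u,v\in\{1,X^{\pm1},Y^{\pm1}\}$.

Treat $X,X^{-1},Y,Y^{-1}$ as free letters. For a letter $u$ and a word $v$, put $S_{ij}(uv)=[S_{ik}(u),S_{kj}(v)]$. By induction on the total length of the words, this does not depend on $k$, and \eqref{St} holds. Indeed, the second relation follows by splitting one of the two elements through a fifth index. The first relation and the independence of $k$ then follow from the Jacobi identity.

The elements of the free algebra which are killed by all $S_{ij}$ form an ideal. It contains the relations stating that $X^{-1},Y^{-1}$ are inverse to $X,Y$. Moreover, the quadratic relations for the nodes $N-1,0$ and $0,1$ show that the elements
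$$
[[E_{N-1,1},E_{0,0}],E_{1,0}],\qquad [[E_{N-1,0},E_{0,1}],E_{1,0}],\qquad [[E_{N-1,0},E_{0,0}],E_{1,1}]
$$
are proportional. So $YX$ is proportional to $XY$ modulo the ideal. The constant is the same as in $R$, because $\mathfrak e$ maps to $\g$.

We obtain surjections $\mathfrak{st}_{m|n}(R)\to\mathfrak e\to[\g,\g]$. Their composition is bijective, since it maps $HC_1(R)$ isomorphically onto $\z$. Finally, $\g=[\g,\g]\oplus\C\lambda$.
\end{proof}

Under this isomorphism, the vertical and horizontal subalgebras of $\E_\s$, extended by $\h$, are the algebras of a vertical and a horizontal annulus containing $P$. Move $P$ into a small disc around the origin, rotate the torus by a right angle, and undo the rotation inside the disc. This mapping class exchanges the two annuli. By Proposition \ref{mcg}, it induces an automorphism which exchanges the two subalgebras, as the Miki automorphism does. Moving the marked points gives the isomorphisms between the algebras $\E_\s[\lambda]$ for different $\s$, and the action of the braid group of the torus modulo diagonal automorphisms.

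\end{document}
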